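\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\bA}{\mathbb A}
\newcommand{\bF}{\mathbb F}
\newcommand{\bG}{\mathbb G}
\newcommand{\bL}{\mathbb L}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bW}{\mathbb W}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\sP}{\mathscr P}
\newcommand{\h}{\mathbf h}
\newcommand{\llp}{(\!(}
\newcommand{\rrp}{)\!)}
\newcommand{\llb}{[\![}
\newcommand{\rrb}{]\!]}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator*{\colim}{colim}
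\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Triv}{\mathrm{Triv}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\scn}{\mathrm{sc}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lm}[thm]{Lemma}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem*{introCor}{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{\'Etale-local triviality of torsors under perfect loop groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected reductive group over $\bQ_p$ and let $R$ be a perfect $\bF_p$-algebra. We prove that every $G$-torsor over $W(R)[1/p]$ is trivial \'etale locally on $\Spec R$, and likewise over any complete discretely valued field with perfect residue field of characteristic $p$. This answers a question of Zhu. The statement was known for the $v$-topology, by work of Ivanov and Ansch\"utz.

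It follows that the \'etale quotient of $LG$ by $\sigma$-conjugation classifies all $G$-isocrystals, that vector bundles over $W(R)[1/p]$ are free if $R$ is Henselian local, and that Witt vector affine flag varieties have the Henselian lifting property of smooth schemes. The proof goes through an equivalence between the $\bA^1$-homotopy types of loop groups in mixed and in equal characteristic.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper determines the topology on a perfect scheme $\Spec R$ in which torsors over $W(R)[1/p]$ become trivial. In the first part we prove that these torsors are homotopy invariant in $R$, which settles the question for tame groups in equal characteristic. In the second part we compare the homotopy types of different loop groups, and use the comparison to treat all groups in both characteristics.

\subsection*{Torsors and the \'etale topology}
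Let $k$ be a complete discretely valued field with uniformizer $\varpi$ and perfect residue field $\kappa$ of characteristic $p$. For a perfect $\kappa$-algebra $R$ put $\bL(R)=\bW(R)[1/\varpi]$. This is $W(R)[1/p]$ if $k=\bQ_p$, and $R\llp t\rrp$ if $k=\kappa\llp t\rrp$. The loop functor of a $k$-scheme $X$ is $LX(R)=X(\bL(R))$.

In order to construct $p$-adic Deligne--Lusztig spaces, Ivanov proved that vector bundles over $\bL(R)$ satisfy arc-descent in $R$ and are free locally in the $v$-topology \cite[Prop.~5.10, Thm.~6.1]{Iva}. Ansch\"utz extended this to torsors under reductive groups \cite[\S11]{Ans}. These results allow one to blow up $\Spec R$. Without blowing up, the known results concern line bundles and tame tori in equal characteristic \cite{BC}, and generically trivial torsors over regular bases \cite{Ces}. Zhu states in \cite[\S3.2]{Zhu25} that he does not know whether an \'etale cover always suffices. We show that it does.

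\begin{thma}[Corollary \ref{cor:etale}]
Let $G$ be a connected reductive group over $k$ and let $R$ be a perfect $\kappa$-algebra. Every $G$-torsor over $\bL(R)$ becomes trivial over $\bL(R')$ for some \'etale cover $R\to R'$.
\end{thma}

There is no restriction on $p$, on the ramification of $G$, or on the singularities of $R$. Theorem A comes from a statement about Henselian pairs. Here and below $R/I$ denotes the perfect quotient $R/\sqrt I$.

\begin{thmb}[Theorem \ref{thm:main}]
Suppose that $G$ is split or that $\kappa$ is algebraically closed. Let $R$ be a perfect $\kappa$-algebra which is Henselian along an ideal $I$. A $G$-torsor over $\bL(R)$ which is trivial over $\bL(R/I)$ is trivial, and $LG(R)\to LG(R/I)$ is surjective.
\end{thmb}

\begin{introCor}[Corollary \ref{cor:vb}]
If $R$ is perfect and Henselian local, every finite projective $\bL(R)$-module is free.
\end{introCor}

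The corollary fails if either ``perfect'' or ``Henselian'' is dropped (Remark \ref{rem:sharp}).

\subsection*{Isocrystals and flag varieties}
Two stacks of $G$-isocrystals are in use. One is the \'etale quotient of $LG$ by $\sigma$-conjugation, on which the local Langlands category of \cite{Zhu25,GHILZ} is built. The other classifies all $G$-torsors over $\bL(R)$ with a Frobenius structure \cite[\S11]{Ans}.

\begin{introCor}[Corollary \ref{cor:isoc}]
The two stacks coincide. In particular, the \'etale quotient satisfies arc-descent, and every $G$-isocrystal comes from a local shtuka \'etale locally.
\end{introCor}

Similarly, $LG\to L(G/P)$ is surjective in the \'etale topology for every parabolic $P$ (Corollary \ref{cor:GP}). This was known in the $v$-topology \cite{Iva,Ans}. Theorem B also shows that every map from an affine perfect scheme to an affine flag variety factors through a perfectly smooth scheme (Corollary \ref{cor:smooth}). By comparison, the complex affine Grassmannian is not locally a union of smooth varieties \cite{FGT}.

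\subsection*{Mixed and equal characteristic}
Over $R\llp t\rrp$ one can deform a torsor by rescaling $t$. Over $W(R)[1/p]$ there is no such deformation. As a substitute we show that, for simply connected $G$, the $\bA^1$-homotopy type of the group $LG$ depends only on its affine root datum (Proposition \ref{prop:htype}), and that this homotopy type detects actual torsors.

\begin{thmc}[Corollary \ref{cor:bij}]
Let $G$ be split, semisimple and simply connected. For every perfect $\kappa$-algebra $R$ there is a natural bijection between the isomorphism classes of $G$-torsors over $\bL(R)$ and over $R\llp t\rrp$ which are trivial Nisnevich locally on $\Spec R$. For $G=\mathrm{SL}_n$ these are all torsors.
\end{thmc}

Categories of sheaves on the affine flag varieties in the two characteristics were compared in \cite{Ban,BCi}, by other methods.

\subsection*{The proof}
In \S\ref{sec:hi} we prove that a torsor over $\bL(R[x])$ which is trivial at $x=0$ is trivial, for $G$ simply connected. For smooth $R$ this follows from the methods of Horrocks, Quillen and Gabber. To reach singular $R$ we resolve it by polynomial rings and use a criterion for descent along blow-ups that is special to perfect schemes (\S\ref{sec:rh}). Formal patching then gives Theorem B for tame groups in equal characteristic (\S\ref{sec:eq}). In \S\ref{sec:htype} we transport torsors from any group to such a group, provided that they are trivial at all points of $\Spec R$. In \S\ref{sec:main} we remove this proviso.

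Several ideas come from elsewhere. Homotopy invariance was deduced from descent along blow-ups by Corti\~nas--Thom for rings of continuous functions \cite{CT}, and by Antieau--Mathew--Morrow for the $K$-theory of perfect rings \cite{AMM}. The reduction to a universal blow-up is modelled on Kerz--Strunk--Tamme \cite{KST}, and our use of the singular complex on Asok--Hoyois--Wendt \cite{AHW}. The decomposition in Proposition \ref{prop:htype} is an algebraic form of the one known for Kac--Moody groups \cite{Kit}. Placing poles along a divisor that splits a group, as in Lemma \ref{lm:push}, goes back to Fedorov--Panin \cite{FP}.

\section{Notation and preliminaries}

\subsection{Notation}

\subsubsection{Setup}
Let $k,\varpi,\kappa$ be as above, let $\cO$ be the ring of integers of $k$, and let $\breve k$ be the completed maximal unramified extension. For a perfect $\kappa$-algebra $R$, the ring $\bW(R)$ is the unique flat $\varpi$-complete $\cO$-algebra lifting $R$. The group $G$ is connected reductive over $k$. We often assume that
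\begin{equation}\tag{$*$}
G\text{ is split, or $\kappa$ is algebraically closed.}
\end{equation}
Then $G$ is quasi-split, by Steinberg's theorem.

\subsubsection{Perfect rings}
Unless we say otherwise, the test rings $R$ and their schemes are perfect over $\kappa$, and all constructions on them are perfected. Thus $R[x]$ means $R[x^{1/p^\infty}]$, and ``smooth'' or ``of finite type'' means the perfection of such an algebra. A monic polynomial has integral exponents. We write $R_f=R[1/f]$, and $\eps$ runs through the numbers $p^{-n}$. For $u,f\in R$, a comparison of homogeneous components shows that
\begin{align}
R[x]\times_{(R/u)[x]}R/u&=\colim\nolimits_\eps R[x_\eps], & x_\eps&=u^\eps x,\label{eq:pinch}\\
R\times_{R_f}R_f[y]&=\colim\nolimits_N R[y_N], & y_N&=y/f^N.\label{eq:dilate}
\end{align}
A \emph{Milnor square} is a fiber product $R=R_1\times_{R_{12}}R_2$ in which $R_1\to R_{12}$ is surjective.

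\subsubsection{Spaces}
Limits and colimits of spaces are homotopy limits and colimits. We use the following fact, which is \cite[Lm.~5.5.6.17]{Lur} applied to each component.
\begin{equation}\label{eq:real}
\text{If $\pi_0Z_\bullet$ is a constant simplicial set, then }|X_\bullet\times_{Z_\bullet}Y_\bullet|\simeq|X_\bullet|\times_{|Z_\bullet|}|Y_\bullet|.
\end{equation}

\subsection{The stack of torsors}
Let $\cX(R)$ be the groupoid of $G$-torsors over $\Spec\bL(R)$. We call its objects \emph{torsors on $R$}. A torsor is \emph{pointwise trivial} if it is trivial on every residue field of $R$. Such torsors form a substack $\cX^0\subseteq\cX$.

\begin{lm}\label{lm:basic}
\begin{itemize}
\item[(i)] $\cX$ is an arc-stack, and every torsor is trivial $v$-locally. In particular, $\cX$ extends to perfect schemes and takes Nisnevich squares and abstract blow-up squares to cartesian squares.
\item[(ii)] $\cX$ takes Milnor squares to cartesian squares.
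\item[(iii)] Let $\Lambda$ be a flat $\cO$-algebra which is Henselian along $\varpi$, with completion $\widehat\Lambda$. Then $H^1(\Lambda[1/\varpi],G)=H^1(\widehat\Lambda[1/\varpi],G)$, and $Y(\Lambda[1/\varpi])$ is dense in $Y(\widehat\Lambda[1/\varpi])$ for every smooth affine $\Lambda[1/\varpi]$-scheme $Y$.
\end{itemize}
\end{lm}

\begin{proof}
For (i) see \cite[Prop.~5.10]{Iva} and \cite[\S11]{Ans}. By the Teichm\"uller expansion, $\bL$ preserves Milnor squares, so (ii) is Milnor patching. Part (iii) is \cite[Prop.~5.4.21, Thm.~5.8.14]{GR}; see also \cite[\S2]{BC}.
\end{proof}

If $R=\colim R_i$ is a filtered colimit, (iii) applies to $\Lambda=\colim\bW(R_i)$. Hence $\pi_0\cX(R)=\colim\pi_0\cX(R_i)$. We refer to this as \emph{continuity}.

\subsection{Parahoric reductions}\label{sec:par}
From here until the end of \S\ref{sec:sc} we assume that $(*)$ holds and that $G$ is \emph{absolutely almost simple and simply connected}.

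Let $\Delta$ be the set of simple affine roots. For $J\subsetneq\Delta$ let $\sP_J$ be the standard parahoric group scheme and let $P_J\subseteq LG$ be its positive loop group. The maximal reductive quotient $M_J$ of $P_J$ is split, and $M_\varnothing$ is a torus. The kernel of $P_J\to M_J$ is an inverse limit of iterated extensions of $\bG_a$. So over an affine base, $P_J$-torsors and $M_J$-torsors have the same isomorphism classes. The affine flag variety $\Fl_J=LG/P_J$ is ind-projective \cite{PR,Zhu17,BS}.

A \emph{$J$-reduction} of $E\in\cX(R)$ is a $\sP_J$-torsor over $\bW(R)$ together with an isomorphism of its generic fiber with $E$. Its \emph{residue} is the associated $M_J$-torsor over $R$. The $J$-reductions of the trivial torsor are the points of $\Fl_J(R)$.

\begin{lm}\label{lm:red}
\begin{itemize}
\item[(i)] A torsor on a field has a $J$-reduction for some $J$. It is trivial if and only if the residue of that reduction is trivial.
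\item[(ii)] Let $R$ be a domain with fraction field $K$, let $E\in\cX(R)$, and fix a $J$-reduction of $E_K$. There are $z_1,\dots,z_m\in K$ such that the reduction extends to the closure of $(z_1,\dots,z_m)$ in $(\bP^1)^m_R$.
\item[(iii)] A torsor on a valuation ring which is trivial on the fraction field is trivial.
\end{itemize}
\end{lm}

\begin{proof}
(i) Let $K$ be the field. The torsor is trivial over the maximal unramified extension of $\bL(K)$, and the twisted Galois action on the building fixes a facet. This gives the reduction \cite[3.12]{BT}. If the residue is trivial, so is the torsor. The converse holds because $LG(K)\to\Fl_J(K)$ is surjective, by the Bruhat decomposition.

(ii) If $B\subseteq B'$, then $\bL(B)\cap\bW(B')=\bW(B)$. So two reductions on $B$ which agree on $B'$ are equal.

Let $V\subseteq K$ be a valuation ring containing $R$. By Lemma \ref{lm:basic}(i), $E$ is trivial on some extension $V'$ of $V$. The reduction extends to $V'$, as $\Fl_J$ is ind-proper. Its two pull-backs to $V'\otimes_VV'$ agree, because this ring is flat over $V$. So it descends to $V$ \cite[Thm.~4.1]{BS}. It then spreads out to a finitely generated $R$-subalgebra $R_V\subseteq V$: spread out the $\sP_J$-torsor, and approximate the isomorphism with $E$ by Lemma \ref{lm:basic}(iii).

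The Riemann--Zariski space is quasi-compact, so there are finitely many $R_V$ such that every valuation ring of $K$ over $R$ contains one of them. Let the $z_i$ be all their generators. The closure of $(z_i)$ is covered by opens mapping to these $\Spec R_V$, and the reductions glue by the first remark.

(iii) By (ii) the torsor has a $\varnothing$-reduction, and $M_\varnothing$-torsors over a local ring are trivial.
\end{proof}

\section{A criterion for rh-descent}\label{sec:rh}

Let $X_0$ be the spectrum of a Noetherian $\kappa$-algebra of finite Krull dimension, not perfected. Let $\cH$ be the $\infty$-topos of sheaves of spaces on separated $X_0$-schemes of finite type for the rh-topology. This topology is generated by Zariski covers and abstract blow-ups. A functor on perfect schemes is regarded as a presheaf by evaluating it on perfections. We use the following facts.
\begin{itemize}
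\item A Zariski sheaf is an rh-sheaf if and only if it takes abstract blow-up squares to cartesian squares, and $\cH$ is hypercomplete \cite{Voe}.
\item Valuation rings form a conservative family of points of $\cH$ \cite{GK}. For a functor $F$ on perfect schemes, the stalk at $V$ is $\colim F(R_i)$, for any presentation of $V_\perf$ as a filtered colimit of algebras of finite type.
\item A presheaf on affine schemes which takes $\varnothing$ to a point, and covers by two principal opens to cartesian squares, extends uniquely to a Zariski sheaf \cite[\S\S2--3]{AHW}. We identify it with this extension.
\end{itemize}
By Lemma \ref{lm:red}(iii) and continuity, $\cX^0$ is the classifying stack $BLG$ formed in $\cH$.

Let $X=\Spec R$, let $a,b\in R$ and put $Z=V(a,b)$. Let $X_{a,b}\subseteq\bP^1_X$ be given by $az_1=bz_0$. The map $X_{a,b}\to X$ is an isomorphism away from $Z$, and the preimage of $Z$ is $\bP^1_Z$. We call the resulting square a \emph{Koszul square}. Put $z=z_1/z_0$. We write $U_0=\{az=b\}$ and $U_1=\{a=bz^{-1}\}$ for the two charts, $U_{01}$ for their intersection, and $Y_i\subseteq U_i$ for the preimage of $Z$.

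\begin{prop}\label{prop:rh}
Let $F$ be a Zariski sheaf of spaces on the perfect separated $X_0$-schemes of finite type. If $F$ takes Koszul squares to cartesian squares, then $F$ is an rh-sheaf.
\end{prop}

\begin{proof}
Let $X'\to X$ be proper and an isomorphism away from a closed subset $Z$. We may assume that $X$ is affine and $Z=V(a_1,\dots,a_r)$. It is enough to treat $X'\to X$ relative to $V(a_r)$, and its base change to $V(a_r)$ relative to $Z$. By induction we may thus assume that $Z=V(a)$.

Fix a point of $F(Z)$. Replace $F$ by the sheaf on $X$-schemes sending $Y$ to the fiber of $F(Y)\to F(Y\times_XZ)$ over that point. The hypothesis is preserved, and now $F(Y)\simeq *$ whenever $a=0$ on $Y$. We must show that $F$ inverts $X'\to X$.

\emph{Step 1.} If $Y$ is affine and $V(c,b)\subseteq V(a)$ in $Y$, then $F$ inverts $Y_{c,b}\to Y$. This is the hypothesis.

\emph{Step 2.} $F$ inverts closed immersions which are isomorphisms away from $V(a)$. Locally these are compositions of maps $V(b)\to Y$ with $ab=0$. Consider the charts of $Y_{a,b}$, which are reduced. On $U_1$ we have $a^2=abz^{-1}=0$, so $a=0$. Hence $F(Y)\simeq F(Y_{a,b})\simeq F(U_0)$. On $U_0$ we have $b^2=abz=0$, so $U_0\to Y$ factors through $V(b)$. Thus $F(V(b))\to F(U_0)$ has a section. It also has a retraction, given by $z=0$. So it is an equivalence, and then so is $F(Y)\to F(V(b))$.

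\emph{Step 3.} Consider the blow-up of an ideal which is locally generated by two elements $c,b$ and is the unit ideal away from $V(a)$. Locally it is a closed subscheme of $Y_{c,b}$, equal to it away from $V(a)$. So $F$ inverts it, and likewise each of its base changes.

\emph{Step 4.} Some blow-up of an ideal $(a^N,b_1,\dots,b_m)$ dominates $X'$ \cite[Tag 081T]{Sta}. Blow up $(a^N,b_1)$, then the sum of the resulting invertible ideal and $(b_2)$, and so on. This gives $X''\to X$ which factors through $X'$ and which $F$ inverts after every base change. The map $X''\to X'$ is the composition of the closed immersion $X''\to X''\times_XX'$ and a projection, and $F$ inverts both. Hence $F$ inverts $X'\to X$.
\end{proof}

\section{Homotopy invariance}\label{sec:hi}

For $H\in\cX(R[x])$ we write $H(c)$ for the pull-back along $x\mapsto c$. We say that $H$ is \emph{constant} if it is isomorphic to the pull-back of $H(0)$. The isomorphism can then be chosen to be the identity at $x=0$.

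\begin{thm}\label{thm:hi}
Let $R$ be any perfect $\kappa$-algebra and let $H\in\cX(R[x])$. If $H(0)$ is trivial, then $H$ is trivial.
\end{thm}

Let $\cN(R)$ be the groupoid of torsors on $R[x]$ with a trivialization at $x=0$. The theorem says that $\cN(R)$ is connected. The automorphism group of the trivial object is
\[
\Pi(R)=\ker\big(LG(R[x])\to LG(R)\big).
\]

\subsection{Smooth algebras}

\begin{lm}\label{lm:field}
Theorem \ref{thm:hi} holds if $R=K$ is a field.
\end{lm}

\begin{proof}
The local rings of $K[x]$ are valuation rings. So by Lemma \ref{lm:red}, $H$ has a $J$-reduction on all of $K[x]$. Its residue comes from an $M_J$-torsor on an ordinary affine line over the perfect field $K$. Such a torsor is constant by the theorem of Raghunathan--Ramanathan \cite{RR}. It is trivial at $0$ by Lemma \ref{lm:red}(i). So the residue is trivial, and hence $H$ is trivial.
\end{proof}

\begin{lm}\label{lm:horrocks}
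Let $R=\kappa[x_1,\dots,x_n]_s$ and let $f\in R[y]$ be monic. A torsor on $R[y]$ which is trivial on $R[y]_f$ is trivial.
\end{lm}

\begin{proof}
Lift $s$ and $f$ to polynomials over $\cO$. The ring $\bW(R[y])$ is the completion of the union of the rings $\cO\langle x_i^{1/q},1/s,y^{1/q}\rangle$, where $q$ runs over the powers of $p$. The same holds after inverting $f$. By Lemma \ref{lm:basic}(iii), and after renaming the variables, the torsor comes from a torsor over $A\langle y\rangle$ which is trivial over $A\langle y,1/f\rangle$. Here $A$ is an affinoid $k$-algebra.

The tubes of $\bA^1$ and of $\bP^1\smallsetminus V(f)$ form an admissible cover of the analytic projective line over $A$. Glue our torsor on the first with the trivial torsor on the second. By rigid GAGA and the Tannakian description of torsors, we get a $G$-torsor on $\bP^1_A$ which is trivial at $\infty$. For a totally isotropic reductive group over any ring $A$, such a torsor is trivial on $\bA^1_A$ \cite[Thm.~4.2]{CF}. Our $G$ is quasi-split, hence totally isotropic.
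\end{proof}

The next lemma is Quillen's patching argument \cite{Qui}.

\begin{lm}\label{lm:quillen}
If $H\in\cX(R[x])$ is constant Zariski locally on $\Spec R$, then it is constant.
\end{lm}

\begin{proof}
The elements $c\in R$ such that $H(x+cy)\cong H(x)$ on $R[x,y]$ form an ideal. Suppose that $H$ is constant on $R_f$. Then $H(x+y)$ and $H(x)$ are isomorphic on $R_f[x,y]$, by an isomorphism which is the identity at $y=0$. By Milnor patching they are isomorphic on $R[x]\times_{R_f[x]}R_f[x,y]$. By \eqref{eq:dilate} and continuity, the ideal contains a power of $f$. So it is the unit ideal. Take $c=1$ and set $x=0$.
\end{proof}

\begin{prop}\label{prop:smooth}
Theorem \ref{thm:hi} holds if $R$ is smooth.
\end{prop}

\begin{proof}
Assume that $R$ is a domain. By Lemma \ref{lm:field} and continuity, $H$ is trivial on $R_h[x]$ for some $h\neq0$. Fix a closed point of $V(h)$. Gabber's presentation lemma \cite[Thm.~3.1.1]{CHK}, \cite{HK} gives a neighborhood $X$ of this point, a principal open $U$ of an affine space, and an \'etale map $X\to\bA^1_U$ with the following property. The set $V(h)\cap X$ maps isomorphically onto a closed subscheme $Z$ which is finite over $U$, and it is the full preimage of $Z$.

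This is a Nisnevich square. So $H|_{X\times\bA^1}$ descends to a torsor on $\bA^1_U\times\bA^1$ which is trivial away from $Z\times\bA^1$. As $Z$ lies in the zero locus of a monic polynomial, Lemma \ref{lm:horrocks} over the base $U\times\bA^1$ shows that this torsor is trivial. Now apply Lemma \ref{lm:quillen}.
\end{proof}

\subsection{Lifting paths}

\begin{lm}\label{lm:lift}
Let $T$ and $S=T/f$ be smooth.
\begin{itemize}
\item[(i)] $\Pi(T)\to\Pi(S)$ is surjective.
\item[(ii)] Let $u\in T$. If $g\in\Pi(S)$ is trivial on $S/u$, it has a lift which is trivial on $T/u$.
\end{itemize}
\end{lm}

\begin{proof}
(i) As $S$ is smooth, there is an \'etale $T$-algebra $T'$ with $T'/f=S$ such that $T'\to S$ has a section. So $g\in\Pi(S)$ lifts to some $g'\in\Pi(T')$. Use $g'(x/f)\in\Pi(T'_f)$ to glue the trivial objects of $\cN(T_f)$ and $\cN(T')$. The result is trivial by Proposition \ref{prop:smooth}. Hence $g'(x/f)=h(x)h'(x)$ with $h\in\Pi(T_f)$ and $h'\in\Pi(T')$, and so
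\[
h(fx)=g'(x)\,h'(fx)^{-1}\quad\text{in }\Pi(T'_f).
\]
The two sides glue to an element of $\Pi(T)$. It lifts $g$, because $h'(fx)$ is trivial on $S$.

(ii) The element $g$ lies in $LG(C)$, where $C=S[x]\times_{(S/u)[x]}S/u$. Let $K(R)$ be the kernel of $\sP_\varnothing(\bW(R))\to\sP_\varnothing(R)$. It is open in $LG(R)$. Coordinates along the unit section identify it with $(\varpi\bW(R))^{\dim G}$, functorially in $R$ and with $1$ corresponding to $0$. By \eqref{eq:pinch} and Lemma \ref{lm:basic}(iii),
\[
g=g_1(u^\eps x)\,g_2\quad\text{with }g_1\in LG(S[x]),\ g_2\in K(C).
\]
Since $g_1(0)g_2(0)=1$, we may arrange that $g_1(0)=g_2(0)=1$. Then the Teichm\"uller coordinates of $g_2$ lie in the radical of $(ux)$, and we lift them to the radical of $(ux)$ in $T[x]$. We lift $g_1$ by (i).
\end{proof}

\subsection{Proof of Theorem \ref{thm:hi}}
By continuity we may assume that $R$ is of finite type. Take $X_0=\Spec\kappa$. The presheaf $\cN$ is an rh-sheaf. We compare it with
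\[
\Phi(R)=\colim_{A\to R}\cN(A),
\]
where $A$ runs through the finitely generated polynomial algebras. There is a natural map $\Phi\to\cN$. The space $\Phi(R)$ is pointed, and it is connected by Proposition \ref{prop:smooth}. So it suffices to show that $\Phi\to\cN$ is an equivalence on algebras of finite type.

The functor $\Phi$ commutes with filtered colimits. A simplicial perfect ring $R_\bullet$ has no higher homotopy groups \cite[Prop.~11.6]{BS}. Hence $|\mathrm{Hom}(A,R_\bullet)|=\mathrm{Hom}(A,\pi_0R_\bullet)$ for $A$ as above, and therefore
\begin{equation}\label{eq:Phi}
\Phi(\pi_0R_\bullet)\simeq|\Phi(R_\bullet)|.
\end{equation}
Call a smooth algebra $T$ \emph{acyclic} if $\Phi\to\cN$ is an equivalence on all finitely generated polynomial algebras over $T$. Polynomial algebras are acyclic.

\subsubsection{Hypersurfaces}
\emph{If $T$ is acyclic and $S=T/f$ is smooth, then $S$ is acyclic.} Since we may adjoin variables to $T$, it is enough to prove that $\Phi(S)\simeq\cN(S)$. Consider the simplicial ring
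\[
T_n=T[w_0,\dots,w_n]/(w_0+\dots+w_n-f),
\]
whose $i$-th face map sets $w_i=0$. Each $T_n$ is a polynomial algebra over $T$, and $\pi_0T_\bullet=S$.

The map $\Pi(T_0)\to\Pi(S)$ is surjective by Lemma \ref{lm:lift}(i). Suppose that $g\in\Pi(T_n)$ is trivial on each $T_n/w_i$. Then it is trivial on $T_n/u$, where $u=w_0\cdots w_n$. By Lemma \ref{lm:lift}(ii) it lifts along $T_{n+1}\to T_{n+1}/w_{n+1}=T_n$ to an element which is trivial modulo $u$. So the augmented Moore complex of $\Pi(T_\bullet)\to\Pi(S)$ is exact. With \eqref{eq:Phi} and Proposition \ref{prop:smooth} we get
\[
\Phi(S)\simeq|B\Pi(T_\bullet)|\simeq B\Pi(S)\simeq\cN(S).
\]

In particular, principal localizations $T[y]/(gy-1)$ of acyclic algebras are acyclic, and $\Phi(0)\simeq*$. By the local structure of \'etale maps, every smooth algebra is Zariski locally acyclic.

\subsubsection{Zariski descent}
A cover of $\Spec R$ by $D(f)$ and $D(g)$ comes from a map $R_0\to R$, where $R_0=\kappa[f,g,c,d]/(cf+dg-1)$. If $R$ is a finitely generated polynomial algebra over $R_0$, all four rings of the square are acyclic. So $\Phi$ takes the square to a cartesian one. By filtered colimits this holds for all polynomial algebras over $R_0$. For general $R$, choose a simplicial resolution by such algebras and apply \eqref{eq:Phi} and \eqref{eq:real}.

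\subsubsection{Koszul squares}
Write $\Phi(X,Z)$ for the fiber of $\Phi(X)\to\Phi(Z)$ over the base point. As $\Phi(Z)$ is connected, we must show that
\begin{equation}\label{eq:kos}
\Phi(X,Z)\to\Phi(U_0,Y_0)\times_{\Phi(U_{01},Y_{01})}\Phi(U_1,Y_1)
\end{equation}
is an equivalence. Suppose first that $R$ is a finitely generated polynomial algebra over $\kappa[a,b]$. Then all eight schemes are affine spaces, or products of affine spaces with $\bG_m$. So they are acyclic, and \eqref{eq:kos} is an equivalence because $\cN$ is an rh-sheaf. Moreover $Y_{01}$ is a retract of $U_{01}$, so $\Phi(U_{01},Y_{01})$ is connected. Both statements pass to arbitrary polynomial algebras over $\kappa[a,b]$.

In general, resolve $R$ by such algebras. All eight rings are obtained from $R$ by base change over $\kappa[a,b]$, so \eqref{eq:Phi} applies to each of them. By \eqref{eq:real}, realization commutes with the four fibers, and then with the fiber product in \eqref{eq:kos}.

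\subsubsection{Conclusion}
By Proposition \ref{prop:rh}, $\Phi$ is an rh-sheaf. A perfect valuation ring over $\kappa$ is a filtered colimit of smooth algebras, by Temkin's inseparable local uniformization \cite{Tem}, \cite[\S4]{AD}. As it is local, it is a filtered colimit of acyclic algebras. So $\Phi\to\cN$ is an equivalence on stalks, and hence an equivalence. \qed

\subsection{Locally trivial torsors}
For $E\in\cX(R)$ and an $R$-algebra $B$, let $\Pi_E(B)$ be the kernel of $\Aut(E_{B[x]})\to\Aut(E_B)$.

\begin{prop}\label{prop:tw}
Let $E\in\cX(R)$ be trivial Nisnevich locally on $\Spec R$.
\begin{itemize}
\item[(i)] Every $H\in\cX(R[x])$ with $H(0)\cong E$ is constant.
\item[(ii)] $\Pi_E(R)\to\Pi_E(R/I)$ is surjective for every ideal $I$.
\end{itemize}
\end{prop}

\begin{proof}
Call an $R$-algebra $B$ \emph{good} if (i) holds for the pull-back of $E$ to every $B$-algebra. Then (ii) holds over every $B$-algebra $B_1$ as well. Indeed, an element $g\in\Pi_E(B_1/I)$ glues two constant torsors to a torsor on $(B_1\times_{B_1/I}B_1)[x]$. This torsor is constant, which says that $g$ is a product of two elements from $\Pi_E(B_1)$.

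By Theorem \ref{thm:hi}, $B$ is good if $E_B$ is trivial. The Nisnevich topology on affine schemes is generated by the squares attached to \'etale maps $B\to B'$ with $B/f=B'/f$ \cite[Prop.~2.3.2]{AHW}. These are stable under base change. So it suffices to show that if $B'$ and $B_f$ are good, then every $H\in\cX(B[x])$ with $H(0)\cong E_B$ is constant.

Choose a surjection $B_f[y]\to B'_f$, $y\mapsto c'$, where $y$ is a finite tuple of variables. Put $B_\infty=B'\times_{B'_f}B_f[y]$. On $B_\infty$, the torsor $H$ is glued from constant torsors on $B'$ and $B_f[y]$ by an element of $\Pi_E(B'_f)$. This element lifts to $\Pi_E(B_f[y])$, as $B_f$ is good. So $H$ is constant on $B_\infty$.

For each $N$ write $c'=c_N+f^Nd_N$, with $c_N$ a tuple in $B_f$ and $d_N$ a tuple in $B'$. Put $y_N=(d_N,(y-c_N)/f^N)$, a tuple in $B_\infty$. The entries of $y_N-fy_{N+1}$ lie in $B'\times_{B'_f}B_f=B$. So we get a map $\colim_NB[y_N]\to B_\infty$ from a colimit of polynomial algebras. It is an isomorphism after base change to $B_f$. After base change to $B'$ it is the isomorphism \eqref{eq:dilate}, in the variables $y_N-d_N$. Hence it is an isomorphism. By continuity $H$ is constant on some $B[y_N]$, and we set $y_N=0$.
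\end{proof}

\section{Tame groups in equal characteristic}\label{sec:eq}

Let $k=\kappa\llp t\rrp$. Let $s^e=t$ with $p\nmid e$, where $e=1$ unless $\kappa$ is algebraically closed. Let $\Gamma$ be the Galois group of $\kappa\llp s\rrp/\kappa\llp t\rrp$, acting by pinned automorphisms on a split, almost simple, simply connected $\kappa$-group $G_0$. We call
\[
G=\big(\Res_{\kappa\llp s\rrp/\kappa\llp t\rrp}G_0\big)^\Gamma
\]
a \emph{standard} group. A $G$-torsor over $A\llp t\rrp$ is the same as a $\Gamma$-equivariant $G_0$-torsor over $A\llp s\rrp$.

\begin{thm}\label{thm:eq}
Let $G$ be standard and let $R$ be Henselian along $I$. If $E\in\cX(R)$ is trivial on $R/I$, then $E$ is trivial.
\end{thm}

\begin{proof}
In this proof $A$ and the rings formed from it are not perfected. By Lemma \ref{lm:basic}(iii) we may assume that $R=A_\perf$, where $A$ is the Henselization of a finitely generated $\kappa$-algebra along an ideal $I$. We may also assume that $E$ comes from a torsor over $A\llp t\rrp$ which is trivial over $(A/I)\llp t\rrp$. By Popescu's theorem, the $I$-adic completion of $A$ is a filtered colimit of smooth $A$-algebras. Each of them has a section modulo $I$, and hence a retraction onto $A$. By continuity we may therefore replace $A$ by its completion.

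We use formal patching, as in \cite{Har}. Put $A_1=\varprojlim(A/I^n)[s^{-1}]$ and $A_0=\varprojlim(A/I^n)\llp s\rrp$. Formal gluing on $\bP^1_{A/I^n}$ along $s=0$ and Grothendieck's existence theorem give
\[
\Coh(\bP^1_A)\simeq\Coh(A\llb s\rrb)\times_{\Coh(A_0)}\Coh(A_1).
\]
Every finite $A\llp s\rrp$-module has a finite $A\llb s\rrb$-lattice. Choosing lattices and clearing denominators, we obtain
\[
\Coh(A[s^{-1}])\simeq\Coh(A\llp s\rrp)\times_{\Coh(A_0)}\Coh(A_1).
\]
The flat map $A[s^{-1}]\to A\llp s\rrp\times A_1$ is faithfully flat, because every point of $\bP^1_A$ specializes to a point over $V(I)$. So the last equivalence respects vector bundles and exact sequences. Hence it holds for $G_0$-torsors, and for $\Gamma$-equivariant $G_0$-torsors.

By Hensel's lemma, $E$ is equivariantly trivial over $A_0$. Glue it with the trivial torsor over $A_1$. This gives an equivariant torsor $\bar E$ over $A[s^{-1}]$ which extends $E$ and is equivariantly trivial at $s^{-1}=0$. Pull it back along the equivariant map
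\[
A[s^{-1}]\to R[x]\llp s\rrp,\qquad s^{-1}\mapsto xs^{-1}.
\]
We get $H\in\cX(R[x])$ with $H(0)$ trivial and $H(1)=E$. By Theorem \ref{thm:hi}, $E$ is trivial.
\end{proof}

Applying this to Henselian local rings, we see that for a standard group
\begin{equation}\label{eq:lt}
\text{every pointwise trivial torsor is trivial Nisnevich locally.}
\end{equation}

\section{The homotopy type of the loop group}\label{sec:htype}

We return to the setup of \S\ref{sec:par}, and fix $X_0$ as in \S\ref{sec:rh}. Let $\h\colon\cH\to\cH$ be the localization onto $\bA^1$-invariant sheaves. It preserves finite products. So it induces a left adjoint from group objects to $\bA^1$-invariant group objects.

\subsection{The singular complex}
For a functor $F$ on perfect rings put $(\Sing F)(R)=|F(R[\Delta^\bullet])|$, where $R[\Delta^n]=R[x_0,\dots,x_n]/(\sum x_i-1)$. It is $\bA^1$-invariant. If $F$ and $\Sing F$ are rh-sheaves, then $\Sing F=\h F$. For a torsor $E$, let $\Triv_E$ be its sheaf of trivializations.

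\begin{prop}\label{prop:sing}
\begin{itemize}
\item[(i)] Let $Y$ be affine and of finite type over $X_0$, and let $E\in\cX(Y)$. Then $\Sing\Triv_E$ is an rh-sheaf on $Y$-schemes. In particular, $\Sing LG=\h LG$.
\item[(ii)] Suppose that \eqref{eq:lt} holds for $G$. Then $\Sing\cX^0\simeq B\h LG$ in $\cH$, and $\pi_0(\Sing\cX^0)(R)=\pi_0\cX^0(R)$ for every $R$.
\end{itemize}
\end{prop}

\begin{proof}
For a Koszul square put $C_i=\cO(U_i)\times_{\cO(Y_i)}\cO(Z)$, for $i\in\{0,1,01\}$. Suppose that a Zariski sheaf takes Milnor squares to cartesian squares. Then it takes the Koszul square to a cartesian square if and only if it does so for $(R,C_0,C_1,C_{01})$. By Proposition \ref{prop:rh}, the sheaf property thus reduces to three kinds of squares $(R,R_1,R_2,R_{12})$ of rings: Zariski squares, Milnor squares, and the squares just described. The stacks $\cX$ and $\cX^0$ take all of these to cartesian squares, also after adjoining variables.

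(i) If $E$ is nontrivial on $R_1$ or on $R_2$, both sides of the map to be considered are empty. Otherwise let $\cY_n$ be the groupoid of torsors on $R[\Delta^n]$ which are trivial on $R_1[\Delta^n]$ and on $R_2[\Delta^n]$. Then $\cY_\bullet$ is the fiber product of the three levelwise connected simplicial groupoids $B(LG(R_i[\Delta^\bullet]))$. By \eqref{eq:real}, the space
\[
\Sing\Triv_E(R_1)\times_{\Sing\Triv_E(R_{12})}\Sing\Triv_E(R_2)
\]
is the space of paths in $|\cY_\bullet|$ from the trivial torsor to $E$. By Theorem \ref{thm:hi} and induction on $n$, a torsor on $R[\Delta^n]$ which is trivial at one vertex is trivial. So $\cY_\bullet$ is the disjoint union of $B(LG(R[\Delta^\bullet]))$ and a simplicial groupoid of nontrivial torsors. Hence the space of paths is empty if $E_R$ is nontrivial, and it is $\Sing LG(R)$ if $E_R$ is trivial. In both cases it equals $\Sing\Triv_E(R)$.

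(ii) By \eqref{eq:lt} and Proposition \ref{prop:tw}(i), the simplicial set $\pi_0\cX^0(R[\Delta^\bullet])$ is constant for every $R$. This gives the formula for $\pi_0$. By \eqref{eq:real} it also shows that $\Sing\cX^0$ is an rh-sheaf with loop space $\Sing LG$. This sheaf is connected, because $\cX^0$ is.
\end{proof}

\subsection{The diagram of reductive quotients}
For $J\subseteq J'\subsetneq\Delta$ let $\bar P_{J,J'}$ be the image of $P_J$ in $M_{J'}$. It is a parabolic subgroup with reductive quotient $M_J$. The maximal split torus $S$ defining our apartment gives a maximal torus in each of these groups. The Levi subgroup of $\bar P_{J,J'}$ containing that torus gives an embedding $M_J\to M_{J'}$. In this way $J\mapsto M_J$ becomes a diagram of perfect algebraic groups.

\begin{prop}\label{prop:htype}
There is an equivalence $\h LG\simeq\colim_{J\subsetneq\Delta}\h M_J$ of $\bA^1$-invariant group objects of $\cH$. Its restriction to each $P_J$ is induced by $P_J\to M_J$.
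\end{prop}

\begin{proof}
Let $V$ be a valuation ring with fraction field $K$. Then $\Fl_J(V)=\Fl_J(K)$, and this is the set of facets of type $J$ in the building of $G$ over $\bL(K)$. In particular, $\Fl_\varnothing(V)\to\Fl_J(V)$ is surjective. As $LG\to\Fl_\varnothing$ has Zariski local sections, it follows that $\Fl_J=LG/P_J$ also in $\cH$.

The stalk at $V$ of $\colim_J\Fl_J$ is the barycentric subdivision of the building, which is contractible. Hence $\colim_J\Fl_J\simeq*$. Dividing by $LG$ gives $BLG\simeq\colim_JBP_J$. The index poset has a least element, so this is also a colimit of pointed objects. Thus $LG\simeq\colim_JP_J$ as group objects, and $\h LG\simeq\colim_J\h P_J$.

Order the pairs $J\subseteq J'$ by declaring $(J_0,J_0')\le(J_1,J_1')$ if $J_0\subseteq J_1\subseteq J_1'\subseteq J_0'$. The projection $(J,J')\mapsto J$ is cofinal. Indeed, the pairs with $J\supseteq J_0$ form the poset of intervals of a poset with a least element, and this is contractible. On the poset of pairs we have maps of diagrams
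\[
P_J\longrightarrow\bar P_{J,J'}\longleftarrow M_J.
\]
As a scheme, $P_J$ is the product of $\bar P_{J,J'}$ and an infinite-dimensional affine space, and $\bar P_{J,J'}$ is the product of $M_J$ and an affine space. So $\h$ inverts both maps. This proves the first claim. The second follows by looking at the pair $(J,J)$.
\end{proof}

\begin{lm}\label{lm:flat}
There is a standard group $G^\flat$ over $\kappa\llp t\rrp$ whose diagram $(M_J^\flat)$ is isomorphic to $(M_J)$. If $G$ is split, we can take for $G^\flat$ the split group of the same type.
\end{lm}

\begin{proof}
For $i\in\Delta$, let $\alpha_i\in X^*(S)$ and $\alpha_i^\vee\in X_*(S)$ be the simple root and coroot of $M_{\{i\}}$. The based root datum of $M_J$ consists of the $\alpha_i,\alpha_i^\vee$ with $i\in J$. Pinning each $M_{\{i\}}$ pins all the $M_J$ compatibly.

Suppose that we find $G^\flat$, an identification of the index sets, and an isomorphism $X_*(S)[1/p]\cong X_*(S^\flat)[1/p]$ under which $\alpha_i^\flat=p^{n_i}\alpha_i$ and $\alpha_i^{\flat\vee}=p^{-n_i}\alpha_i^\vee$ for some $n_i\in\bZ$. Frobenius is invertible on perfect groups. So the isogeny theorem \cite{Ste} gives unique isomorphisms $M_J\cong M_J^\flat$ which induce this map on tori and are powers of Frobenius on the pinned simple root groups. By uniqueness they commute with the embeddings.

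If $G$ splits over a tame extension, let $G^\flat$ be the standard group with the same absolute root datum and the same action of inertia. Then $X_*(S)$ and the $\alpha_i,\alpha_i^\vee$ are the same for both groups \cite[\S\S3.5, 4]{Tit}.

Otherwise, either $p=2$ and $G$ is an outer form split by a quadratic extension, or $p=3$ and $G$ is a triality form of $D_4$. In these cases the affine Coxeter diagram of $G$ is a tree, and each nonzero off-diagonal Cartan integer $a_{ij}=\langle\alpha_i^\vee,\alpha_j\rangle$ is minus a power of $p$ \cite[\S4]{Tit}. Let $G^\flat$ be the split simply connected group with the same affine Coxeter diagram. Its Cartan integers have the same property, and the products $a_{ij}a_{ji}$ agree for the two groups. Moving along the tree, we find integers $n_i$ with $a_{ij}^\flat=p^{n_j-n_i}a_{ij}$. Both groups are simply connected, so $X_*(S)[1/p]$ and $X_*(S^\flat)[1/p]$ are spanned by the coroots. The roots separate their elements. So each of these lattices is recovered from the Cartan matrix, and we get the required isomorphism.
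\end{proof}

\subsection{Transport of torsors}
Fix $G^\flat$ as in the lemma, and write $\cX^\flat$ for its stack of torsors.

\begin{cor}\label{cor:transport}
For affine $Y$ of finite type over $X_0$ there is a map $E\mapsto E^\flat$ from $\pi_0\cX^0(Y)$ to $\pi_0\cX^{\flat,0}(Y)$, compatible with pull-back, with the following properties.
\begin{itemize}
\item[(i)] $E^\flat$ is trivial if and only if $E$ is trivial.
\item[(ii)] If $E$ has a $J$-reduction with residue $\xi$, then $E^\flat$ has a $J$-reduction with residue $\xi$.
\end{itemize}
\end{cor}

\begin{proof}
By Propositions \ref{prop:htype} and \ref{prop:sing}(ii), together with \eqref{eq:lt} for $G^\flat$, we have maps
\[
\cX^0=BLG\longrightarrow B\h LG\simeq B\h LG^\flat\simeq\Sing\cX^{\flat,0}.
\]
Take sections over $Y$ and pass to $\pi_0$. This defines $E^\flat$, and it is trivial if $E$ is.

Suppose that $E^\flat$ is trivial. Then the $\h LG$-torsor induced from $\Triv_E$ has a section over $Y$. The group $\h LG=\Sing LG$ acts on $\Sing\Triv_E$, which is a sheaf by Proposition \ref{prop:sing}(i). So the induced torsor maps to $\Sing\Triv_E$. Hence $\Sing\Triv_E(Y)$ is nonempty, and so $\Triv_E(Y)$ is nonempty. This proves (i).

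In (ii), the reduction is rh-locally pulled back from $LG\to\Fl_J$, so it is an rh-locally trivial $P_J$-torsor. The same is then true of the $P_J^\flat$-torsor with residue $\xi$. By Proposition \ref{prop:htype}, the images of these two torsors in $B\h LG\simeq B\h LG^\flat$ both equal the image of $\xi$.
\end{proof}

\section{Henselian pairs}\label{sec:main}

\begin{thm}\label{thm:main}
Let $G$ be connected reductive and assume $(*)$. Let $R$ be Henselian along $I$. If $E\in\cX(R)$ is trivial on $R/I$, then $E$ is trivial. Moreover, $LG(R)\to LG(R/I)$ is surjective.
\end{thm}

The second claim follows from the first. Indeed, $R\times_{R/I}R$ is Henselian along $I\times I$. So the torsor on it glued by $g\in LG(R/I)$ is trivial, and $g$ is a product of two elements from $LG(R)$.

For the first claim we may assume, by continuity, that $X=\Spec R$ is the perfection of a scheme $X_0$ as in \S\ref{sec:rh} which is Henselian along $I$.

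\subsection{Descent along a Jouanolou device}
Corollary \ref{cor:transport} applies only to pointwise trivial torsors. For a general torsor we will transport a parahoric reduction instead. Such a reduction exists only on a modification of $X$, and can be transported only after passing to an affine bundle over it. The next lemma brings the result back down.

Let $Q=\{(z,w)\in\bP^1\times\bP^1:z\ne w\}$. This is an affine scheme, and an $\bA^1$-bundle over the first factor.

\begin{lm}\label{lm:push}
Let $C$ be a perfect $\kappa$-algebra, let $a\in C$, and let $f\in C[y]$ be monic of degree $d\ge1$. Let $W\subseteq\bP^1_C$ be closed and put $W'=W\times_{\bP^1}Q$. Suppose that $E'\in\cX^\flat(W')$ is trivial on $V(a)$, and at every point with values in a field in which $f$ has a root. Then there is $E''\in\cX^\flat(W)$ with the following properties. It is trivial on $V(a)$, and for every $w\in W$ there is a $\kappa(w)$-point $w'$ of $W'$ above $w$ with $E''_w\cong E'_{w'}$.
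\end{lm}

\begin{proof}
Let $\Spec B\subseteq W$ be the locus $z\ne\infty$. Its preimage in $W'$ is $\Spec B[x]$, where $x=1/(w-z)$. Let $H$ be the restriction of $E'$ to $B[x]$, and fix a trivialization $\tau$ of $E'$ on $V(a)$.

Put $u=af(y)\in B[y]$ and $B_1=B[y]/u$. The torsor $H(0)$ is pointwise trivial on $B_1$. By \eqref{eq:lt} and Proposition \ref{prop:tw}(i), there is an isomorphism $H\cong H(0)$ on $B_1[x]$ which is the identity at $x=0$. By Proposition \ref{prop:tw}(ii) we can choose it so that modulo $a$ it carries $\tau$ to $\tau(0)$. By Milnor patching, $H$ descends to a torsor $H_\infty$ on
\[
B_\infty=B[y,x]\times_{B_1[x]}B_1
\]
whose restriction to $B_1$ is $H(0)$. By \eqref{eq:pinch} and continuity, $H_\infty$ is the pull-back of a torsor $\widetilde H$ on $B[y,x']$ along $x'\mapsto u^\eps x$, for some $\eps$.

Choose a power $q$ of $p$ with $q\eps>1$, and put $g(z)=f(z^q)^{1/q}$. This is a monic polynomial of degree $d$, as $C$ is perfect. The formula $x=-z^{d-1}/g(z)$ defines a section $\sigma$ of $W'\to W$ over $W\smallsetminus V(g)$. It is regular at $z=\infty$, because there $w=z-g(z)/z^{d-1}$ is finite. Define a map of $B$-algebras
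\[
\rho\colon B[y,x']\to B,\qquad y\mapsto z^q,\qquad x'\mapsto-a^\eps g^{q\eps-1}z^{d-1}.
\]
On $B_g$ we have $\rho(x')=\rho(u)^\eps\cdot(-z^{d-1}/g)$. So $\rho^*\widetilde H$ and $\sigma^*E'$ agree there, and we let $E''$ be the torsor glued from them.

Modulo $ag$, the map $\rho$ kills $x'$ and $u$, so it factors through $B[y,x']\to B_\infty\to B_1$. Hence $E''$ is $H(0)$ on $B/ag$. This gives the points $w'$ over $V(g)$, and elsewhere we take $w'=\sigma(w)$. Modulo $a$, the trivialization $\tau(0)$ of $\rho^*\widetilde H$ agrees on $B_g$ with $\sigma^*\tau$, by our choice of the isomorphism $H\cong H(0)$. So $E''$ is trivial on $V(a)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main} for absolutely almost simple, simply connected groups}\label{sec:sc}

\subsubsection{Pointwise trivial torsors}\label{sec:pt}
Suppose that $E$ is pointwise trivial. Then $E^\flat$ is defined, and it is trivial on $R/I$. By Theorem \ref{thm:eq} it is trivial. By Corollary \ref{cor:transport}(i), so is $E$.

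\subsubsection{The generic point}
Every closed subscheme of $X$ is Henselian along $I$. By Noetherian induction we may thus assume that $E$ is trivial on every proper closed subscheme of $X$. By \S\ref{sec:pt} it remains to treat the case where $R$ is a domain and $I\neq0$, and to show that $E$ is trivial on the fraction field $K$.

Choose a $J$-reduction of $E_K$, and $z_1,\dots,z_m\in K$ as in Lemma \ref{lm:red}(ii). Let $X_i$ be the closure of $(z_1,\dots,z_i)$ in $(\bP^1)^i_X$. The reduction extends to $X_m$. Let $\xi$ be its residue. Choose $0\neq a\in I$ with $az_i\in R$ for all $i$, so that each $X_i\to X$ is an isomorphism over $D(a)$.

By Lemma \ref{lm:red}(i), $\xi$ is trivial at every non-generic point of $D(a)$. Choose a monic $f\in R[y]$ which is irreducible over $K$ and such that $\xi$ is trivial over $K[y]/f$. Then $\xi$ is trivial at every point of $D(a)$ with values in a field in which $f$ has a root.

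Consider the affine schemes $W_i'=X_i\times_{(\bP^1)^i}Q^i$, with $W_0'=X$. By descending induction we construct torsors $E_i\in\cX^\flat(W_i')$ such that
\begin{itemize}
\item[(a)] $E_i$ is trivial on $V(a)$;
\item[(b)] at each field-valued point of $W_i'$ over $D(a)$, the torsor $E_i$ is trivial if and only if $\xi$ is.
\end{itemize}

As $W_m'$ is affine, $\xi$ lifts to a $P_J^\flat$-torsor on it. Let $E_m$ be the induced $G^\flat$-torsor. Then (b) holds by Lemma \ref{lm:red}(i). On $V(a)\subseteq W_m'$ the pull-back of $E$ is trivial and has a $J$-reduction with residue $\xi$. So (a) holds by Corollary \ref{cor:transport}.

Suppose that $E_i$ is given, with $i\geq 1$. The scheme $W_i=W'_{i-1}\times_{X_{i-1}}X_i$ is closed in the projective line over $W'_{i-1}$, and $W_i'=W_i\times_{\bP^1}Q$. By (a), (b) and the choice of $f$, Lemma \ref{lm:push} applies to $E_i$. It gives a torsor on $W_i$ which again satisfies (a) and (b). The map $W_i\to W'_{i-1}$ is proper and an isomorphism over $D(a)$. So by Lemma \ref{lm:basic}(i), this torsor glues with the trivial torsor on $V(a)\subseteq W'_{i-1}$. The result is $E_{i-1}$.

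Finally, $E_0\in\cX^\flat(R)$ is trivial on $V(a)\supseteq V(I)$. By Theorem \ref{thm:eq} it is trivial. By (b), $\xi$ is trivial over $K$, and hence so is $E_K$. \qed

\subsection{Proof of Theorem \ref{thm:main} in general}
A simply connected semisimple group satisfying $(*)$ is a product of Weil restrictions of absolutely almost simple groups along totally ramified extensions $k'/k$. The ring $\bL(R)\otimes_kk'$ is the analogue of $\bL(R)$ for $k'$. So the theorem holds for such groups, by Shapiro's lemma.

Now let $G$ be arbitrary, and let $G_\scn\to G$ be the simply connected cover of its derived group, with kernel $\mu$. Let $T$ be the centralizer of a maximal split torus, and let $T_\scn$ be its preimage. We work with $v$-sheaves. The map $G_\scn\times T\to G$ is a $T_\scn$-torsor, so it is surjective on loop groups by Lemma \ref{lm:basic}(i). We get an exact sequence
\[
1\to L\mu\to LG_\scn\to LG\to D\to1,\qquad D=\operatorname{coker}(LT_\scn\to LT).
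\]
Here $L\mu$ is the finite \'etale $\kappa$-group attached to $\mu(\breve k)$.

The loop group of a torus is an extension of the inertia coinvariants of its cocharacter lattice by the positive loop group of its connected N\'eron model \cite[\S5]{PR}, \cite[\S1.4]{Zhu17}. For $T_\scn$ these coinvariants are torsion-free and inject into those for $T$. Hence $D$ is an extension of a finitely generated constant group $\pi$ by a quotient $D^0$ of such a positive loop group. In particular, $D^0$ is an inverse limit of iterated extensions of $\bG_m$ and $\bG_a$.

\emph{We claim that every section over $R/I$ of the $D$-torsor attached to $E$ lifts to $R$.} For finite \'etale coefficients, $v$-cohomology equals \'etale cohomology \cite[Thm.~5.4]{BM}, and this is the same for $R$ and $R/I$ \cite{Gab}. By Lemma \ref{lm:basic}(i) and continuity, $E$ is trivial on a $v$-cover of finite type. So the associated $\pi$-torsor has a class in the \v Cech cohomology of that cover, which is finitely generated. This class vanishes with coefficients in $\pi/n$ for all $n$. Its components in the finite part of $\pi$ are therefore zero. Its components in the free part are divisible by every $n$, so they are zero too. As $R$ and $R/I$ have the same idempotents, the given section of the $\pi$-torsor lifts. Next, $v$-torsors under $\bG_m$ and $\bG_a$ are Zariski torsors \cite[Thm.~4.1]{BS}, and their sections lift along $R\to R/I$. Applying this successively to the layers of $D^0$ proves the claim.

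Thus $E$ comes from a torsor under $LG_\scn/L\mu$ which is trivial on $R/I$. Its lifts to $LG_\scn$ form an $L\mu$-gerbe with a given section over $R/I$. By the same comparison of cohomology, that section lifts to $R$. So $E$ is induced from a $G_\scn$-torsor which is trivial on $R/I$, and this torsor is trivial. \qed

\section{Applications}

\subsection{Local triviality}

\begin{cor}\label{cor:etale}
For any connected reductive $G$ over $k$ and any perfect $\kappa$-algebra $R$, every $E\in\cX(R)$ is trivial \'etale locally on $\Spec R$.
\end{cor}

\begin{proof}
By continuity we may assume that $R$ is strictly Henselian local. Then $R$ is a $\bar\kappa$-algebra, and we may replace $k$ by $\breve k$ without changing $\bL(R)$. The residue field of $R$ is algebraically closed, so $E$ is trivial on it by Steinberg's theorem. Apply Theorem \ref{thm:main}.
\end{proof}

\begin{cor}\label{cor:vb}
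If $R$ is Henselian local, every finite projective $\bL(R)$-module is free. For arbitrary $R$, every such module is free Nisnevich locally on $\Spec R$.
\end{cor}

\begin{proof}
Suppose that $R$ is Henselian local. The idempotents of $\bL(R)$ lie in $\bW(R)$, so the rank is constant. The ring $\bL(R/\mathfrak m)$ is a field. Apply Theorem \ref{thm:main} to $\mathrm{GL}_n$. The second claim follows by continuity.
\end{proof}

\begin{rem}\label{rem:sharp}
Let $R$ be the perfected local ring of an irreducible nodal curve at its node. It has a nontrivial $\bZ$-torsor, and $L\bG_m=L^+\bG_m\times\bZ$. So $\bL(R)$ has a nontrivial line bundle. If $R$ is the strict Henselization of a cusp, not perfected, then $\operatorname{Pic}R\llp t\rrp\neq0$ by Gabber's formula \cite[\S3.1]{BC}.
\end{rem}

\begin{cor}\label{cor:bij}
Theorem C holds.
\end{cor}

\begin{proof}
We may assume that $G$ is almost simple. By Theorem \ref{thm:main}, statement \eqref{eq:lt} holds for $G$. Take $X_0=\Spec\kappa$. For $R$ of finite type, Proposition \ref{prop:sing}(ii) identifies both sets with $\pi_0$ of the sections of $B\h LG\simeq B\h LG^\flat$ over $R$. The general case follows by continuity. All $\mathrm{SL}_n$-torsors are pointwise trivial, which gives the last claim.
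\end{proof}

\subsection{Isocrystals and quotients}

\begin{cor}\label{cor:isoc}
Let $\kappa$ be finite, and let $\sigma$ be the Frobenius of $\bL(R)$ over $k$. The \'etale quotient stack $[LG/\mathrm{Ad}_\sigma LG]$ classifies all pairs $(E,\varphi)$ with $E\in\cX(R)$ and $\varphi\colon\sigma^*E\cong E$. It is an arc-stack. For any parahoric model $\sP$ of $G$, each such pair comes from a local $\sP$-shtuka \'etale locally on $\Spec R$.
\end{cor}

\begin{proof}
The \'etale quotient classifies the pairs in which $E$ is trivial \'etale locally. By Corollary \ref{cor:etale} these are all pairs. They satisfy arc-descent by Lemma \ref{lm:basic}(i). A trivialization of $E$ provides the shtuka.
\end{proof}

\begin{cor}\label{cor:GP}
Let $H\subseteq G$ be a parabolic subgroup or a connected reductive subgroup. Then $L(G/H)$ is the \'etale quotient $LG/LH$.
\end{cor}

\begin{proof}
A point of $L(G/H)(R)$ lifts to $LG(R)$ if and only if the corresponding $H$-torsor over $\bL(R)$ is trivial. The unipotent radical of $H$ is split, so this is the case as soon as the torsor under the reductive quotient is trivial. Apply Corollary \ref{cor:etale}.
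\end{proof}

\subsection{Affine flag varieties}

\begin{cor}\label{cor:smooth}
Assume $(*)$, let $\sP$ be a parahoric model of $G$, and let $\Fl=LG/L^+\sP$. If $R$ is Henselian along $I$, then $\Fl(R)\to\Fl(R/I)$ is surjective. Every map from an affine perfect scheme to $\Fl$ factors through the perfection of a smooth affine $\kappa$-scheme.
\end{cor}

\begin{proof}
A point of $\Fl(R/I)$ is a $\sP$-torsor over $\bW(R/I)$ with a trivialization over $\bL(R/I)$. The torsor is determined by its special fiber, which lifts to $R$ because $\sP$ is smooth and affine \cite[Thm.~2.1.6]{BC}. By the first claim of Theorem \ref{thm:main}, the lifted torsor is trivial over $\bL(R)$. By the second claim, the given trivialization lifts.

The functor $\Fl$ commutes with filtered colimits of rings. So for the last assertion it is enough to consider a point of $\Fl(A/I)$, where $A$ is a finitely generated polynomial algebra. This point lifts to the Henselization of $A$ along $I$, and hence to an \'etale $A$-algebra.
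\end{proof}

\end{document}
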